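\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}}

\title{Strong well-posedness for critical SPDEs\\ with continuous drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove pathwise uniqueness and strong existence for the critical SPDE
\[
dX_t=AX_t\,dt+(-A)^{1/2}F(X_t)\,dt+dW_t,\qquad X_0=x\in H,
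\]
for every initial point and every continuous $F:H\to H$ of at most linear growth. The noise is cylindrical, and $A$ is self-adjoint and negative definite with trace class inverse. No modulus of continuity and no smallness is required of $F$. The result applies to stochastic Burgers-type systems and to three-dimensional Cahn--Hilliard equations with continuous nonlinearities. It follows from a pathwise uniqueness criterion valid for arbitrary Borel drifts. The proof uses no Zvonkin transformation. We derive a linear system for two moment densities of the difference of two solutions, and close it by dimension-free Gaussian $L^2$-estimates. We also construct a bounded $F$ with Lipschitz coordinates for which uniqueness in law holds but no strong solution exists.
\end{abstract}

\section{Introduction}

This paper concerns strong solutions of the critical stochastic evolution equation
\begin{equation}\label{sde}
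dX_t=AX_t\,dt+(-A)^{1/2}F(X_t)\,dt+dW_t,\qquad X_0=x\in H.
\end{equation}
The state space $H$ is a separable Hilbert space with norm $|\cdot|$, and $W$ is a cylindrical Wiener process on it. The operator $A$ is self-adjoint and negative definite, and its inverse has finite trace (Hypothesis \ref{hyp} below). A mild solution is a continuous adapted $H$-valued process satisfying
\begin{equation}\label{mild}
X_t=e^{tA}x+\int_0^t(-A)^{1/2}e^{(t-s)A}F(X_s)\,ds+W_A(t),\qquad W_A(t)=\int_0^te^{(t-s)A}dW_s .
\end{equation}
It is \emph{strong} if it is adapted to the augmented filtration of $W$. Our main result is the following.

\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp}, let $F:H\to H$ be continuous and let $x\in H$.

(i) Pathwise uniqueness holds: two mild solutions driven by the same $W$ coincide as long as both are defined.

(ii) There is a strong mild solution on a random interval $[0,\zeta)$, $\zeta>0$, such that $\sup_{t<\zeta}|F(X_t)|=\infty$ on $\{\zeta<\infty\}$. We have $\zeta=\infty$ if
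\begin{equation}\label{growth}
|F(y)|\le C_F(1+|y|),\qquad y\in H.
\end{equation}

(iii) Let $x_n\to x$. Let $F_n$ be continuous maps which satisfy \eqref{growth} with a common constant and converge to $F$ uniformly on compact sets. Then the corresponding solutions converge to $X$ in probability in $C([0,S];H)$, for every $S>0$.
\end{theorem}

Part (iii) contains continuous dependence on the initial point and convergence of the Galerkin approximations. Burgers-type and Cahn--Hilliard equations are treated in Section 2.

Most earlier work on \eqref{sde} deals with uniqueness in law. For H\"older continuous $F$ of small norm this follows from Da Prato \cite{DaPrato}. Priola \cite{Priola} stated it for continuous $F$ satisfying \eqref{growth}, but the proof used an $L^\infty$ gradient estimate which is false in infinite dimensions \cite{DoleraPriola}. The correction \cite{Correction} proves uniqueness in law for locally H\"older $F$ and poses the continuous case as an open problem. When the exponent $1/2$ in \eqref{sde} is lowered, uniqueness in law needs no H\"older condition \cite{BOS}.

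The closest pathwise result is due to Addona, Bignamini, Orrieri and Scarpa \cite[Section 2]{ABOS}. For \eqref{sde} it has three requirements: $F$ is locally $\theta$-H\"older, $F$ is uniformly close to a constant on all of $H$, and $(-A)^{-\theta+\eta}$ is of trace class for some $\eta>0$. The last one means $\theta>1/2$ for Burgers-type equations and $\theta>3/4$ for the Cahn--Hilliard equation in dimension three. That paper lists two open problems in the critical case: removing the smallness condition from pathwise uniqueness, and removing the H\"older condition from uniqueness in law. Theorem \ref{main} dispenses with all three requirements, and so settles both.

We also recall what is known for a bounded drift $B:H\to H$ in place of $(-A)^{1/2}F$. The finite-dimensional theory is due to Zvonkin \cite{Zvonkin} and Veretennikov \cite{Veretennikov}. In Hilbert spaces, pathwise uniqueness is proved in \cite{DF,ABGS} for H\"older $B$, and in \cite{DFPR} for Borel $B$ and almost every initial point.

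We obtain Theorem \ref{main} from a criterion in which $F$ has no regularity at all. For $\omega>0$ and $v\in H$ set
\[
|v|_\omega=|(-A)^{1/2}(\omega-A)^{-1/2}v|,\qquad\text{and fix}\qquad \eps=\tfrac1{12}.
\]
These norms are equivalent to $|\cdot|$ and not larger than it. They decrease to zero as $\omega\to\infty$, uniformly on compact sets. We call a solution \emph{tame} if, almost surely, for every $S>0$ there is a (random) $\omega$ such that
\[
|F(X_t)|_\omega\le\eps\qquad\text{for a.e. }t\in[0,S].
\]
In particular, a solution is tame whenever $t\mapsto F(X_t)$ is continuous in $H$.

\begin{theorem}\label{borel}
Assume Hypothesis \ref{hyp} and let $F:H\to H$ be Borel.

(i) Every tame solution is strong. Two tame solutions with the same initial point and the same noise coincide.

(ii) Assertions (i) and (ii) of Theorem \ref{main} hold provided that
\begin{equation}\label{local}
\text{every $z\in H$ has a neighbourhood on which $|F|_\omega\le\eps$ for some $\omega=\omega(z)$.}
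\end{equation}
\end{theorem}

Condition \eqref{local} holds if $\limsup_{y\to z}|F(y)-F(z)|<\eps$ for all $z$, hence for every continuous $F$. It still holds after adding $(-A)^{-\eta}B$ to such an $F$, where $\eta\in(0,1/2]$ and $B$ is Borel and locally bounded, because $|(-A)^{-\eta}v|_\omega\le\omega^{-\eta}|v|$. Thus all subcritical locally bounded drifts are included.

Our last result shows that strong solvability at the critical exponent is not a consequence of uniqueness in law.

\begin{theorem}\label{counter}
Let $A$ be the Dirichlet Laplacian on $H=L^2(0,\pi)$. There are a bounded map $F:H\to H$, each of whose Fourier coordinates is Lipschitz continuous, and a point $x^*\in H$ with the following properties. Weak existence and uniqueness in law hold for \eqref{sde} for every $x\in H$. For $x=x^*$, pathwise uniqueness fails and there is no strong solution.
\end{theorem}

Hence continuity of $F$ into the weak topology is not enough in Theorem \ref{main}, and $\eps$ cannot be taken arbitrarily large in Theorem \ref{borel}. The classical example of this kind has a path-dependent drift \cite{Tsirelson}. For finite-dimensional examples with distributional drift see \cite{HCR}.

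Let us describe the proof. Take two solutions $X,Y$ with the same noise. Let $D=X-Y$, and let $Z$ be a uniformly chosen point of the segment between them. We study the measures
\[
\E[D_t\otimes D_t;\,Z_t\in dy]\qquad\text{and}\qquad \E[D_t;\,X_t\in dy]-\E[D_t;\,Y_t\in dy]
\]
through their densities with respect to the law at time $t$ of the Ornstein--Uhlenbeck process started at $x$. This moving reference measure allows every initial point. An integration by parts along the segment shows that the two densities solve a linear system in which $F$ is never differentiated. If the second density is weighted by $(\omega-A)^{-1/2}$, every term of the system is controlled by maximal $L^2$-regularity. For a small drift both densities must then vanish.

The estimates are proved in Section 3 and the system is treated in Section 4. Section 5 constructs strong solutions for small drifts, Section 6 removes the smallness, and Section 7 contains the counterexample.

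Several ingredients are classical. Lemmas \ref{ode} and \ref{div} are a time-dependent $L^2$ form of Meyer's inequalities (cf.\ \cite{CG}). The absorption argument in Lemma \ref{density} follows the pattern of \cite[Chapter 7]{SV}. Convex combinations of two solutions are used, for instance, in \cite{DFPR}, and moving derivatives from the drift onto Gaussian kernels is a basic idea of \cite{Davie}. The new step is the system of Section 4.

\begin{remark}\label{colour}
Theorem \ref{borel}(i) is proved for processes with values in $\R^\N$, with no trace condition. It therefore covers
\[
dX_t=AX_t\,dt+B(X_t)\,dt+(-A)^{-\delta}dW_t
\]
for any continuous $B:\dom((-A)^{a})\to\dom((-A)^{-\beta})$ with $\beta+\delta\le1/2$. Indeed, $(-A)^\delta X$ solves \eqref{sde} with $F(y)=(-A)^{\delta-1/2}B((-A)^{-\delta}y)$, extended by zero where it is undefined. It is tame if $X$ is continuous in $\dom((-A)^a)$. So such solutions are pathwise unique in the whole range of parameters of \cite{ABOS}, including the critical line.
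\end{remark}

\subsection{Notations and preliminaries}

\begin{hypothesis}\label{hyp}
The operator $A$ is self-adjoint, and there is an orthonormal basis $(e_k)$ of $H$ with $Ae_k=-\lambda_ke_k$, $\lambda_k>0$ and $\sum_k\lambda_k^{-1}<\infty$.
\end{hypothesis}

We identify $H$ with $\ell^2$, a Borel subset of the Polish space $E=\R^\N$, and extend maps defined on $H$ by zero. The projection on the first $N$ coordinates is $\pi_N$. Tensor powers of $H$ carry the Hilbert--Schmidt norm.

Filtrations satisfy the usual conditions. A cylindrical Wiener process is a sequence $W=(W^{(k)})$ of independent Brownian motions, adapted to $(\F_t)$, whose increments after time $t$ are jointly independent of $\F_t$. For Borel $F:E\to H$, a \emph{solution} is a continuous adapted $E$-valued process such that
\begin{equation}\label{coord}
X^{(k)}_t=X^{(k)}_0-\lambda_k\int_0^tX^{(k)}_s\,ds+\lambda_k^{1/2}\int_0^tF_k(X_s)\,ds+W^{(k)}_t,\qquad k\ge1,
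\end{equation}
with absolutely convergent integrals. Solutions on $[0,\tau]$, for a bounded stopping time $\tau$, are defined in the same way. Sections 1.2 and 3--5, and the proof of Theorem \ref{borel}(i), use only that $\lambda_k>0$.

Under Hypothesis \ref{hyp} the process $W_A$ is continuous in $H$ \cite{IMMTZ}. We have $\|(-A)^{1/2}e^{tA}\|\le t^{-1/2}$, and for $p>2$ the operator
\begin{equation}\label{Q}
Q:L^p(0,S;H)\to C([0,S];H),\qquad Qg(t)=\int_0^t(-A)^{1/2}e^{(t-s)A}g(s)\,ds,
\end{equation}
is compact \cite[Section 4]{Correction}. If $x\in H$ and $F(X)$ is essentially bounded on bounded time intervals, then \eqref{coord} is equivalent to \eqref{mild}, and $X$ is continuous in $H$.

We shall pass to the limit in law in triples $(X^n,Y^n,W)$ of continuous adapted processes. Independence is preserved by such limits. Hence the last component of a limit is a cylindrical Wiener process for the augmented filtration of the limit triple. By Skorokhod's theorem, we may assume almost sure convergence when identifying the limit.

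\subsection{A Hermite basis along the Ornstein--Uhlenbeck process}

Fix $x\in E$ and $\omega>0$, and set
\[
T=\frac1{2\omega},\qquad \ell_k=\lambda_k+\omega,\qquad \kappa_k(t)=\frac{\lambda_k}{1-e^{-2\lambda_kt}},\qquad \mu^x_t=\bigotimes_{k\ge1}N\Big(e^{-\lambda_kt}x_k,\frac1{2\kappa_k(t)}\Big).
\]
Then $\mu_t^x$ is the law of $X_t$ when $F=0$. The function $s/(1-e^{-s})$ is increasing and at least $\max(1,s)$. Therefore
\begin{equation}\label{kappa}
t\kappa_k(t)\text{ is increasing},\qquad t\kappa_k(t)\ge\tfrac12,\qquad \ell_k\le2\kappa_k(t),\qquad 0<t\le T.
\end{equation}
Let $p_n$ be the orthonormal Hermite polynomials for $N(0,1)$. They satisfy $p_n'=\sqrt n\,p_{n-1}$ and $p_n''-zp_n'=-np_n$. For a finitely supported multi-index $\alpha$ put
\[
h_\alpha(t,y)=\prod_kp_{\alpha_k}(z_k),\qquad z_k=\sqrt{2\kappa_k(t)}\,(y_k-e^{-\lambda_kt}x_k),\qquad \kappa_\alpha=\sum_k\alpha_k\kappa_k .
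\]
For each $t>0$ the functions $h_\alpha(t,\cdot)$ form an orthonormal basis of $L^2(\mu_t^x)$. Let $L=\sum_k(\frac12\partial_k^2-\lambda_ky_k\partial_k)$. From $\kappa_k'=2\kappa_k(\lambda_k-\kappa_k)$ we get $(\partial_t-\lambda_ky_k\partial_k)z_k=-\kappa_kz_k$. Writing $\mathbf 1_k$ for the $k$-th unit multi-index, we conclude that
\begin{equation}\label{hermite}
(\partial_t+L)h_\alpha=-\kappa_\alpha h_\alpha,\qquad \partial_kh_\alpha=\sqrt{2\alpha_k\kappa_k}\;h_{\alpha-\mathbf 1_k}.
\end{equation}

We use the probability measures
\[
\nu(dt)=\frac{dt}{2\sqrt{Tt}}\quad\text{on }(0,T],\qquad \mu(dt,dy)=\nu(dt)\,\mu^x_t(dy)\quad\text{on }(0,T]\times E .
\]
For a function $G(t,y)$ with values in a separable Hilbert space, $\|G\|$ is its norm in $L^2(\mu)$. We write $(G,\phi)$ for the function $t\mapsto\int G(t,y)\phi(t,y)\,\mu_t^x(dy)$. For a countable family $g=(g_\iota)$ of functions of $t$ we put $\|g\|^2=\sum_\iota\int g_\iota^2\,d\nu$. By Parseval's identity, $\|G\|$ is the norm of the family $((G_i,h_\alpha))_{i,\alpha}$, where the $G_i$ are the coordinates of $G$.

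\section{Examples}

\subsection{Stochastic Burgers-type systems}

For $u$ with values in $\R^d$ consider
\[
du=\partial_\xi^2u\,dt+\partial_\xi h(u)\,dt+dW_t,\qquad \xi\in(0,\pi),
\]
with Dirichlet conditions and space-time white noise. Take $H=L^2(0,\pi;\R^d)$. The operator $(-A)^{-1/2}\partial_\xi$ extends to a contraction of $H$ \cite[Section 2]{Correction}, and the equation is \eqref{sde} with $F(u)=(-A)^{-1/2}\partial_\xi h(u)$.

If $h:\R^d\to\R^d$ is continuous and grows at most linearly, the same is true of $F$. By Theorem \ref{main}, the system has a unique global strong solution for every $u_0\in H$. This also holds for the nonlocal flux $u\,g(|u|_H)$ with $g$ bounded and continuous. By Theorem \ref{borel}(ii), one may add to $h$ any Borel function whose supremum norm is less than $\eps/\sqrt\pi$.

\subsection{Three-dimensional stochastic Cahn--Hilliard equations}

On $\mathcal O=(0,\pi)^3$ consider
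\[
du=-\Delta^2u\,dt+\Delta h(u)\,dt+dW_t,\qquad \partial_nu=\partial_n\Delta u=0\ \text{ on }\partial\mathcal O .
\]
Let $H$ be the space of functions in $L^2(\mathcal O)$ with mean zero, and let $A=-\Delta^2$. The eigenvalues of $-A$ are $|k|^4$, where $k$ runs over the nonzero triples of nonnegative integers, so Hypothesis \ref{hyp} holds. Here $-F(u)$ is the projection of $h(u)$ on $H$. The equation is therefore strongly well posed for every $u_0\in H$ and every continuous $h:\R\to\R$ of at most linear growth.

In both examples uniqueness needs no growth condition. Let $h$ be any continuous function, and put $F(u)=0$ when $h(u)\notin L^2$. A solution which is jointly continuous in time and space, up to the boundary, is tame. Such solutions are thus strong and pathwise unique. This covers $h(u)=u^2/2+g(u)$ and $h(u)=u^3-u+g(u)$ with arbitrary continuous $g$.

\section{Dimension-free regularity results}

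We keep the notation of Section 1.2. The first lemma is maximal regularity for a single Hermite coefficient.

\begin{lemma}\label{ode}
Let $r=\kappa_\alpha+c$ with a constant $c\ge0$. Let $u$ be bounded and locally absolutely continuous on $(0,T]$, and suppose that $u'+ru=rg$ with $g\in L^2(\nu)$. If $\alpha=0$, assume also that $c>0$ and $u(t)=O(t)$ as $t\to0$. Then $\|u\|\le2\|g\|$.
\end{lemma}

\begin{proof}
Put $w=t^{-1/2}/r$. If $\alpha\ne0$, then $tr$ is increasing and at least $1/2$ by \eqref{kappa}. Writing $w=t^{1/2}/(tr)$, we get $w\le2t^{1/2}$ and $w'\le t^{-1/2}$. If $\alpha=0$, then $w'\le0$. In both cases $wu^2\to0$ as $t\to0$, and
\[
(wu^2)'=w'u^2+2t^{-1/2}(gu-u^2)\le t^{-1/2}(2gu-u^2).
\]
Integration over $(0,T]$ gives $\|u\|^2\le2\|g\|\,\|u\|$, and $\|u\|$ is finite.
\end{proof}

\begin{lemma}\label{div}
Let $G\in L^2(\mu;H)$ and $\tilde G\in L^2(\mu;H\otimes H)$. Then the following families, indexed by $\alpha\ne0$, satisfy
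\begin{align}
\Big\|\kappa_\alpha^{-1/2}\sum_k(G_k,\partial_kh_\alpha)\Big\|&\le\sqrt2\,\|G\|,\label{div1}\\
\Big\|\kappa_\alpha^{-1}\sum_k\ell_k^{1/2}(G_k,\partial_kh_\alpha)\Big\|&\le2\|G\|,\label{div2}\\
\Big\|\kappa_\alpha^{-1}\sum_{k,l}(\tilde G_{kl},\partial_k\partial_lh_\alpha)\Big\|&\le2\|\tilde G\|.\label{div3}
\end{align}
\end{lemma}

\begin{proof}
For each $\alpha$ the sums are finite. By \eqref{hermite} and the Cauchy--Schwarz inequality,
\[
\Big|\sum_k(G_k,\partial_kh_\alpha)\Big|^2\le2\kappa_\alpha\sum_{k:\,\alpha_k\ge1}(G_k,h_{\alpha-\mathbf 1_k})^2 .
\]
Divide by $\kappa_\alpha$ and sum over $\alpha$. Each pair $(k,\alpha-\mathbf 1_k)$ occurs once, so integration in $t$ gives \eqref{div1}. For \eqref{div2}, the factor $2\kappa_\alpha$ is replaced by
\[
\sum_k2\alpha_k\kappa_k\ell_k\le4\sum_k\alpha_k\kappa_k^2\le4\kappa_\alpha^2,
\]
where we used \eqref{kappa}. Finally, $\partial_k\partial_lh_\alpha$ is either zero or a multiple of $h_{\alpha-\mathbf 1_k-\mathbf 1_l}$. The squares of the coefficients add up to at most $\sum_{k,l}4\alpha_k\alpha_l\kappa_k\kappa_l=4\kappa_\alpha^2$, and \eqref{div3} follows in the same way.
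\end{proof}

We call a continuous adapted $E$-valued process $Z$ on $[0,T]$ \emph{admissible, with drift $a$,} if $a$ is a progressively measurable $H$-valued process, $|a|\le\eps$, and
\[
dZ^{(k)}_t=-\lambda_kZ^{(k)}_tdt+\ell_k^{1/2}a^{(k)}_tdt+dW^{(k)}_t,\qquad Z_0=x .
\]
In this case $z_k(t,Z_t)$ is the sum of a standard Gaussian variable and a term bounded by $(2\kappa_k\ell_k)^{1/2}\eps t$. So every moment of $h_\alpha(t,Z_t)$ is bounded on $(0,T]$. By It\^o's formula and \eqref{hermite},
\begin{equation}\label{ito}
dh_\alpha(t,Z_t)=\Big(-\kappa_\alpha h_\alpha+\sum_k\ell_k^{1/2}a^{(k)}_t\partial_kh_\alpha\Big)(t,Z_t)\,dt+\sum_k\partial_kh_\alpha(t,Z_t)\,dW_t^{(k)} .
\end{equation}
The last term is a square integrable martingale on each interval $[\delta,T]$, $\delta>0$.

\begin{lemma}\label{density}
If $Z$ is admissible, then the law of $(t,Z_t)$ under $\nu\otimes\P$ has a density $\rho_Z$ with respect to $\mu$, and $\|\rho_Z\|\le2$.
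\end{lemma}

\begin{proof}
Fix $N$. The process $(\ell_k^{1/2}a^{(k)})_{k\le N}$ is bounded. By Girsanov's theorem, $\pi_NZ$ is an Ornstein--Uhlenbeck process under an equivalent probability $\mathbb Q$ with $d\P/d\mathbb Q\in L^2(\mathbb Q)$. Hence the law of $(t,\pi_NZ_t)$ has a square integrable density $\rho^N$ with respect to the corresponding marginal of $\mu$. We regard $\rho^N$ as an element of $L^2(\mu)$.

Let $G$ be the product of $\rho^N$ and the conditional expectation of $a_t$ given $(t,\pi_NZ_t)$. Then $|G|\le\eps\rho^N$. If $\alpha\neq0$ is supported in $\{1,\dots,N\}$, then by \eqref{ito} the function $u=\E h_\alpha(t,Z_t)=(\rho^N,h_\alpha)$ solves
\[
u'+\kappa_\alpha u=\sum_k\ell_k^{1/2}(G_k,\partial_kh_\alpha).
\]
The other coefficients of $\rho^N-1$ vanish. Lemma \ref{ode} and \eqref{div2} give
\[
\|\rho^N-1\|\le4\|G\|\le\tfrac13\|\rho^N\|,
\]
and so $\|\rho^N\|\le2$. Under $\mu$ the sequence $(\rho^N)$ is a martingale bounded in $L^2$. Its limit is the required density.
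\end{proof}

Let $Z$ be admissible, and let $\xi$ be a bounded measurable process with values in a separable Hilbert space. We define
\[
[\xi]_Z(t,y)=\rho_Z(t,y)\;\E_{\nu\otimes\P}\big[\xi_t\,\big|\,(t,Z_t)=(t,y)\big].
\]
By Lemma \ref{density}, $\|[\xi]_Z\|<\infty$. If $\phi$ is $h_\alpha$ or one of its spatial derivatives, and $g$ is a bounded Borel function on $E$, then
\begin{equation}\label{bracket}
\E[\xi_t\,\phi(t,Z_t)]=([\xi]_Z,\phi)(t)\ \text{ for a.e. }t,\qquad [g(Z)\xi]_Z=g\,[\xi]_Z .
\end{equation}
The next inequality lets us work with Hilbert--Schmidt norms throughout, so that no trace has to be estimated.

\begin{lemma}\label{positive}
Let $Z$ be admissible, and let $a$ and $D$ be bounded measurable $H$-valued processes with $|a|\le\eps$. Then
\[
\big|[a\otimes D\otimes D]_Z\big|\le\eps\,\big|[D\otimes D]_Z\big|\qquad\mu\text{-a.e.}
\]
\end{lemma}

\begin{proof}
Let $(a,D)$ and $(a',D')$ be independent samples from the conditional law of $(a_t,D_t)$ given $(t,Z_t)=(t,y)$. Then
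\[
|\E[a\otimes D\otimes D]|^2=\E[\langle a,a'\rangle\langle D,D'\rangle^2]\le\eps^2\,\E\langle D,D'\rangle^2=\eps^2|\E[D\otimes D]|^2 .
\]
Multiply by $\rho_Z(t,y)^2$.
\end{proof}

\section{Proof of pathwise uniqueness when $|F|_\omega\le\eps$}

In this section and the next, $F:E\to H$ is Borel and, for some $\omega>0$,
\begin{equation}\label{small}
\sup_{y\in E}|F(y)|_\omega\le\eps .
\end{equation}
Put $f_k=(\lambda_k/\ell_k)^{1/2}F_k$. Then $|f|\le\eps$, and a solution $X$ starting at $x$ is admissible with drift $f(X)$.

\begin{proposition}\label{unique}
Assume \eqref{small}. Two solutions $X,Y$ on $[0,T]$ with the same noise and the same initial point $x\in E$ coincide.
\end{proposition}

\begin{proof}
We omit the time variable and write coordinates as subscripts.

\step{I step. The two densities.} The difference $D=X-Y$ solves
\begin{equation}\label{D}
D_i'=-\lambda_iD_i+\ell_i^{1/2}\big(f_i(X)-f_i(Y)\big),\qquad D_i(0)=0 .
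\end{equation}
Thus $|D_i(t)|\le2\eps\ell_i^{1/2}t$. Moreover $D$ is a bounded $H$-valued process, since $\|(\omega-A)^{1/2}e^{sA}\|\le\omega^{1/2}+s^{-1/2}$.

Enlarge the probability space by an independent variable $\theta$, uniform on $[0,1]$, and include it in $\F_0$. Set
\[
Z=\theta X+(1-\theta)Y,\qquad a=\theta f(X)+(1-\theta)f(Y).
\]
Since $X$ and $Y$ have the same noise, $Z$ is admissible with drift $a$. With $\gamma(t)=e^{-2\omega t}$, define
\begin{align*}
M_{ij}&=\gamma\,[D_iD_j]_Z, & m_j&=\gamma\,\ell_j^{-1/2}\big([D_j]_X-[D_j]_Y\big),\\
K_{ijk}&=\gamma\,[a_iD_jD_k]_Z, & J_{ij}&=f_i\,m_j .
\end{align*}
By Lemma \ref{density} and $\ell_j\ge\omega$, the norms $\|M\|$ and $\|m\|$ are finite. By $|f|\le\eps$ and Lemma \ref{positive},
\begin{equation}\label{JK}
\|J\|\le\eps\|m\|,\qquad\|K\|\le\eps\|M\| .
\end{equation}

\step{II step. Integration by parts along the segment.} Let $\phi$ be $h_\alpha$ or one of its spatial derivatives. We have
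\[
\frac{d}{d\theta}\big(a_i\,\phi(Z)\big)=\big(f_i(X)-f_i(Y)\big)\phi(Z)+a_i\sum_kD_k\,\partial_k\phi(Z).
\]
The integral of the left side over $\theta\in[0,1]$ is $f_i(X)\phi(X)-f_i(Y)\phi(Y)$. In these boundary terms $f$ and $\phi$ are evaluated at the same point, so the second identity in \eqref{bracket} applies to them. Multiplying by $\gamma D_j$ and taking expectations, we obtain for a.e.\ $t$
\begin{equation}\label{key}
\gamma\,\E\big[\big(f_i(X)-f_i(Y)\big)D_j\,\phi(Z)\big]=\ell_j^{1/2}(J_{ij},\phi)-\sum_k(K_{ijk},\partial_k\phi).
\end{equation}

\step{III step. The equation for $M$.} Fix $i,j,\alpha$ and let
\[
u=\gamma\,\E[D_iD_jh_\alpha(Z)]=(M_{ij},h_\alpha),\qquad r=\kappa_\alpha+\ell_i+\ell_j .
\]
The function $u$ is $O(t^2)$. By \eqref{ito}, \eqref{D} and \eqref{key} it is locally absolutely continuous, and
\begin{equation}\label{eqM}
u'+ru=\sum_k\ell_k^{1/2}(K_{kij},\partial_kh_\alpha)+S_{ij\alpha}+S_{ji\alpha},
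\end{equation}
where
\[
S_{ij\alpha}=(\ell_i\ell_j)^{1/2}(J_{ij},h_\alpha)-\ell_i^{1/2}\sum_k(K_{ijk},\partial_kh_\alpha).
\]
We divide the right side of \eqref{eqM} by $r$ and estimate it as a family indexed by $(i,j,\alpha)$. The terms containing $\partial_kh_\alpha$ vanish for $\alpha=0$. Since $r\ge\kappa_\alpha$, we may apply \eqref{div2} for each pair $(i,j)$ and sum the squares. This bounds the first term by $2\|K\|$. Since $r\ge2(\ell_i\ell_j)^{1/2}$ and $r\ge2(\ell_i\kappa_\alpha)^{1/2}$, Parseval's identity and \eqref{div1} give
\[
\|S_{ij\alpha}/r\|=\|S_{ji\alpha}/r\|\le\tfrac12\|J\|+\tfrac{\sqrt2}2\|K\| .
\]
Lemma \ref{ode}, applied to each $(i,j,\alpha)$, now yields
\begin{equation}\label{estM}
\|M\|\le2\big(\|J\|+(2+\sqrt2)\|K\|\big)\le2\|J\|+7\|K\| .
\end{equation}

\step{IV step. The equation for $m$.} Fix $j,\alpha$ and let
\[
u=\gamma\,\ell_j^{-1/2}\,\E\big[D_j\big(h_\alpha(X)-h_\alpha(Y)\big)\big]=(m_j,h_\alpha).
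\]
This function is bounded, and it vanishes if $\alpha=0$. For $\alpha\ne0$ put $r=\kappa_\alpha+\lambda_j+2\omega$. Formula \eqref{ito} for $X$ and for $Y$, together with \eqref{D}, gives
\[
u'+ru=\sum_k\ell_k^{1/2}(J_{kj},\partial_kh_\alpha)+\gamma\,\E\big[\big(f_j(X)-f_j(Y)\big)\big(h_\alpha(X)-h_\alpha(Y)\big)\big].
\]
Now $h_\alpha(X)-h_\alpha(Y)=\int_0^1\sum_kD_k\,\partial_kh_\alpha(Z)\,d\theta$. We apply \eqref{key} to each summand, with $\phi=\partial_kh_\alpha$, and get
\begin{equation}\label{eqm}
u'+ru=\sum_k\ell_k^{1/2}(J_{kj}+J_{jk},\partial_kh_\alpha)-\sum_{k,l}(K_{jkl},\partial_k\partial_lh_\alpha).
\end{equation}
As $r\ge\kappa_\alpha$, Lemma \ref{ode}, \eqref{div2} and \eqref{div3} give
\begin{equation}\label{estm}
\|m\|\le2\big(4\|J\|+2\|K\|\big)=8\|J\|+4\|K\| .
\end{equation}

\step{V step. Conclusion.} Adding \eqref{estM} and \eqref{estm} and using \eqref{JK}, we find
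\[
\|M\|+\|m\|\le10\eps\|m\|+11\eps\|M\|\le\tfrac{11}{12}\big(\|M\|+\|m\|\big).
\]
The norms are finite, so $M=0$. In particular $\gamma\,\E D_i^2=(M_{ii},1)=0$ for a.e.\ $t$ and all $i$. By continuity of the paths, $X=Y$.
\end{proof}

\section{Proof of strong existence when $|F|_\omega\le\eps$}

We allow random initial data, because in Section 6 we restart solutions at stopping times.

\begin{proposition}\label{exist}
Assume \eqref{small}. Let $W$ be a cylindrical Wiener process and let $\xi$ be an $\F_0$-measurable $E$-valued random variable. There is exactly one solution on $[0,\infty)$ with $X_0=\xi$. It is adapted to the augmented filtration generated by $\xi$ and $W$.
\end{proposition}

\begin{proof}
The time $T$ depends only on $\omega$. So it suffices to work on $[0,T]$ and then iterate.

\step{I step. Conditioning on $\xi$.} Given two solutions, disintegrate the law of $(X,Y,W)$ on path space with respect to $\xi$. For almost every value $x$, under the conditional law the last component is a cylindrical Wiener process for the canonical filtration, and the first two are solutions starting at $x$. Proposition \ref{unique} therefore gives uniqueness.

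Let $\bar\mu=\iint\mu^x_t\,\nu(dt)\,\P(\xi\in dx)$, a probability measure on $E$. The same disintegration, Lemma \ref{density} and Jensen's inequality give
\begin{equation}\label{krylov}
\int_0^T\E|\phi(X_t)|\,\nu(dt)\le2\|\phi\|_{L^2(\bar\mu)}
\end{equation}
for bounded Borel $\phi$. This holds for any solution starting at $\xi$ of any equation satisfying \eqref{small}.

\step{II step. Approximation.} Choose maps $f^n:E\to H$, each a Lipschitz function of finitely many coordinates, with $f^n\to f$ in $L^2(\bar\mu;H)$. After composing with the projection on the ball of radius $\eps$, we have $|f^n|\le\eps$. The equation with $f^n$ in place of $f$ reduces to a finite-dimensional Lipschitz system. It has a solution $X^n$ adapted to $\xi$ and $W$.

The $k$-th coordinate of $X^n$ is the sum of a process which does not depend on $n$ and a function which vanishes at $0$ and has Lipschitz constant at most $2\eps\ell_k^{1/2}$. So $(X^n)$ is tight in $C([0,T];E)$.

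Suppose that copies $(\hat X^n,\hat W^n)$ of $(X^n,W)$ converge almost surely to $(\hat X,\hat W)$ along a subsequence. We claim that the limit satisfies \eqref{coord}. Estimate \eqref{krylov} passes to $\hat X$ for bounded continuous $\phi$. It extends to bounded Borel $\phi$ by approximation in $L^2$ of the sum of $\bar\mu$ and the occupation measure of $\hat X$. Inserting the continuous map $f^p$, we get for every $p$
\[
\limsup_n\int_0^T\E\big|f^n(\hat X^n_t)-f(\hat X_t)\big|\,\nu(dt)\le4\|f^p-f\|_{L^2(\bar\mu;H)} .
\]
Letting $p\to\infty$ proves the claim.

\step{III step. Convergence in probability.} We argue as in \cite{GK}. Let $n_i,n_i'\to\infty$. By the second step, every limit in law of $(X^{n_i},X^{n_i'},W)$ is a pair of solutions with the same initial value and the same noise. By the first step these coincide. Hence $(X^n)$ is Cauchy in probability in $C([0,T];E)$. Its limit is adapted to $\xi$ and $W$, and it is a solution by the claim above.
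\end{proof}

\section{Proof of Theorems \ref{main} and \ref{borel}}

Let $F:E\to H$ be Borel, and fix $x$ and $W$. For an integer $n\ge1$, the map $F^{[n]}=F\,1_{\{|F|_n\le\eps\}}$ satisfies \eqref{small} with $\omega=n$. Let $X^{[n]}$ be the strong solution for $F^{[n]}$ starting at $x$.

\begin{lemma}\label{stop}
Let $\tau$ be a bounded stopping time, and let $X$ be a solution for $F$ on $[0,\tau]$ starting at $x$. Suppose that, almost surely, $|F(X_t)|_n\le\eps$ for a.e.\ $t\le\tau$. Then $X=X^{[n]}$ on $[0,\tau]$.
\end{lemma}

\begin{proof}
On $[0,\tau]$ the process $X$ solves the equation for $F^{[n]}$. Continue it by the solution for $F^{[n]}$ which Proposition \ref{exist} provides for the filtration $(\F_{\tau+t})$, the noise $W_{\tau+\cdot}-W_\tau$ and the initial value $X_\tau$. The result is a global solution for $F^{[n]}$ starting at $x$. By Proposition \ref{exist} it equals $X^{[n]}$.
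\end{proof}

\begin{proof}[Proof of Theorem \ref{borel}]
(i) Let $X$ be a tame solution, and consider the stopping times
\[
\tau_n=n\wedge\inf\Big\{t:\int_0^t1_{\{|F(X_s)|_n>\eps\}}\,ds>0\Big\}.
\]
Tameness gives $\tau_n\to\infty$. By Lemma \ref{stop}, almost surely $X_t=\lim_nX^{[n]}_t$ for all $t$. The right side is adapted to $W$ and depends only on $F$, $x$ and $W$. This proves (i). For a solution which is tame on $[0,\tau]$, use $\tau_n\wedge\tau$ instead.

(ii) Let $O_n$ be the interior in $H$ of $\{|F|_n\le\eps\}$. By \eqref{local} these sets increase to $H$, so each compact set lies in one of them. Hence every mild solution is tame, and pathwise uniqueness follows from (i).

Each $F^{[n]}$ is bounded, so $X^{[n]}$ is continuous in $H$. Let $\sigma_n=n\wedge\inf\{t:X_t^{[n]}\notin O_n\}$. On $[0,\sigma_n]$ the process $X^{[n]}$ solves the equation for $F$, and by Lemma \ref{stop} it agrees there with $X^{[n+1]}$. Thus $\sigma_n$ increases to a limit $\zeta$, and the $X^{[n]}$ define a strong mild solution $X$ on $[0,\zeta)$. Since $x\in O_n$ for large $n$, we have $\zeta>0$.

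Consider a path for which $\zeta<\infty$ and $F(X)$ is bounded on $[0,\zeta)$. By \eqref{mild} and \eqref{Q} it extends continuously to $[0,\zeta]$. Its range then lies in $O_n$ for some $n>\zeta$. But $\sigma_n\le\zeta<n$ forces $X_{\sigma_n}\notin O_n$, a contradiction. So $F(X)$ is unbounded on $[0,\zeta)$ whenever $\zeta<\infty$. Under \eqref{growth}, formula \eqref{mild} and Gronwall's lemma with the kernel $(t-s)^{-1/2}$ give
\begin{equation}\label{apriori}
\sup_{t<\zeta\wedge S}|X_t|\le C(S,C_F)\Big(1+|x|+\sup_{t\le S}|W_A(t)|\Big),\qquad S>0 .
\end{equation}
Therefore $\zeta=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A continuous $F$ satisfies \eqref{local}, because $|F(y)|_\omega\le|F(y)-F(z)|+|F(z)|_\omega$. This gives (i) and (ii).

For (iii), let $X^n$ be the solution with data $(x_n,F_n)$. By \eqref{apriori}, $\sup_n\sup_{t\le S}|F_n(X^n_t)|$ is almost surely finite. Since $Q$ is compact, $(X^n)$ is tight in $C([0,S];H)$. Moreover $F_n(y_n)\to F(y)$ whenever $y_n\to y$. So every limit in law of $(X^n,X,W)$ consists of two mild solutions of \eqref{sde} and their common noise. These solutions coincide by (i). Hence $\sup_{t\le S}|X^n_t-X_t|\to0$ in probability.
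\end{proof}

\section{Uniqueness in law without strong solutions}

We prove Theorem \ref{counter}, so now $\lambda_k=k^2$. As in \cite{Tsirelson}, the drift acts through a cascade which accumulates at time zero. The mode $2^j$ is forced only at times of order $4^{-j}$, by a function of the modes $2^{j+1}$ and $2^{j+2}$. The remaining modes serve as a clock. Each stage has bounded Girsanov cost, which gives uniqueness in law. On the other hand, each stage tends to amplify small differences, as in the random standard map \cite{BXY}.

\subsection{Construction of the drift}

Let $P$ be the orthogonal projection on the modes $k\notin\{2,4,8,\dots\}$, and let $x^*=\sum_{k\text{ odd}}k^{-3/4}e_k$. A Riemann sum shows that, as $t\to0$,
\[
|x^*-e^{tA}x^*|^2\sim c_*^2\,t^{1/4},\qquad c_*^2=\frac12\int_0^\infty s^{-3/2}(1-e^{-s^2})^2ds .
\]
Put $\Theta(y)=(|Py-x^*|/c_*)^8$. Let $\Lambda\ge e^2$ be a large constant, to be chosen in the second step below. Take a smooth $\chi\ge0$ with integral one and compact support in $(3,3+\Lambda^{-2})$. Define
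\begin{equation}\label{example}
\begin{gathered}
\psi(u,v)=\Lambda\sin u+\Lambda\arctan(v/\Lambda),\\
F(y)=\sum_{j\ge1}\chi\big(4^j\Theta(y)\big)\,\psi\big(2^{j+1}y_{2^{j+1}},\,2^{j+2}y_{2^{j+2}}\big)\,e_{2^j}.
\end{gathered}
\end{equation}
At most one term of the sum is nonzero, and $|\psi|\le3\Lambda$. So $F$ is bounded, and each coordinate of $F$ is Lipschitz.

Since $PF=0$, every solution satisfies $PX_t=e^{tA}Px+PW_A(t)$. Thus $\Theta_t=\Theta(X_t)$ is a continuous process determined by $x$ and $PW$. By Kolmogorov's criterion, $W_A$ is locally $1/5$-H\"older in $H$ and continuous in $\dom((-A)^{1/8})$. The latter space does not contain $x^*$. Hence, almost surely,
\begin{equation}\label{clock}
\Theta_t>0\ \text{ for all }t>0,\qquad\text{and}\qquad\lim_{t\to0}\Theta_t/t=1\ \text{ if }Px=x^* .
\end{equation}
The variables $U_j=2^jX^{(2^j)}$ solve
\begin{equation}\label{cascade}
dU_j=4^j\big(-U_j+\chi_j(t)\,\psi(U_{j+1},U_{j+2})\big)dt+2^jdW^{(2^j)},\qquad\chi_j(t)=\chi(4^j\Theta_t).
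\end{equation}
The increments of $(W^{(2^j)})_j$ after time $t$ are independent of $\F_t\vee\sigma(PW)$. We may therefore condition on $PW$ and treat the $\chi_j$ as deterministic.

Set $t_j=4^{-j}$ and $I_j=[3t_j,(3+\Lambda^{-2})t_j]\subset(t_j,t_{j-1})$. Fix $S\ge1$ and suppose that $Px=x^*$. By \eqref{clock} there is a finite $j_0$, determined by $PW$, such that on $[0,S]$
\begin{equation}\label{windows}
\begin{aligned}
&\chi_j=0\text{ outside }I_j\ \text{ and }\ \tfrac12\le4^j\textstyle\int_{I_j}\chi_j\,dt\le2&&\text{for }j\ge j_0,\\
&\chi_j=0\text{ on }[0,t_{j_0}]&&\text{for }j<j_0 .
\end{aligned}
\end{equation}

\subsection{Proof of Theorem \ref{counter}}

\step{I step. Uniqueness in law.} If $Px\ne x^*$, then $\Theta_t$ is bounded away from zero on $[0,S]$. Only finitely many $\chi_j$ are then nonzero, and \eqref{cascade} determines the solution as a function of $W$.

Let $Px=x^*$ and condition on $PW$. For $n\ge j_0$ put $V_n=(U_1,\dots,U_{n+2})(t_n)$. By \eqref{windows}, the first $n$ modes have not been forced before $t_n$, so the first $n$ coordinates of $V_n$ have the same law for all solutions. Also, after $t_n$ the first $n+2$ equations in \eqref{cascade} form a closed Lipschitz system. Thus the law of $V_n$ determines that of $(U_1,\dots,U_{n+2})$ on $[t_n,S]$, and the transition kernel from $V_{n+2}$ to $V_n$ is the same for all solutions.

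Take two values of $V_{n+2}$ which differ only in the last two coordinates. On $[t_{n+2},t_n]$ only $U_{n+1}$ and $U_{n+2}$ are forced. So the first $n$ coordinates of $V_n$ have the same law for both values, and they are independent of the last two. The Girsanov energy of the forcing is at most
\[
\sum_{j=n+1}^{n+2}\int_{I_j}4^j\chi_j^2\,\|\psi\|_\infty^2\,dt\le36\Lambda^2\|\chi\|_\infty=:\mathcal E .
\]
By Girsanov's theorem and Jensen's inequality, the two laws of $(U_{n+1},U_{n+2})(t_n)$ have densities $\varrho,\varrho'$ with respect to one Gaussian measure, and the integrals of $1/\varrho$ and $1/\varrho'$ are at most $e^{\mathcal E}$. By Markov's inequality, $\varrho\wedge\varrho'\ge e^{-\mathcal E}/4$ on a set of measure at least $1/2$. Hence the two transitions can be coupled so that the first $n$ coordinates always agree, and all coordinates agree with probability at least $e^{-\mathcal E}/8$.

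Start this coupling from $V_{n+2p}$, and keep the two chains together once they meet. For any two solutions, the laws of $V_n$ are then within total variation distance $(1-e^{-\mathcal E}/8)^p$. Letting $p\to\infty$, and then $n\to\infty$ and $S\to\infty$, we obtain uniqueness in law.

\step{II step. Differences do not die out.} Let $x=x^*$ and $S=1$. Define $F^n$ and $\tilde F^n$ by deleting the terms $j>n$ in \eqref{example} and replacing $\psi$ in the $n$-th term by $1$ and by $0$, respectively. These maps are Lipschitz, and bounded uniformly in $n$. Let $X^n$ and $\tilde X^n$ be the corresponding solutions, driven by the same $W$, with rescaled modes $U_j$ and $\tilde U_j$. We condition on $PW$ and take $n>j_0$. In this step $c,C>0$ denote absolute constants.

The processes $G_j=2^jW_A^{(2^j)}$ are independent, and the law of $G_j(t_j\,\cdot)$ does not depend on $j$. Put $\G_j=\sigma(G_i:i\ge j)$. For $j\ge j_0$ and $\max I_j\le t\le1$,
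\[
U_j(t)=G_j(t)+v_je^{-4^jt},\qquad\tilde U_j(t)=G_j(t)+\tilde v_je^{-4^jt},
\]
where $v_j$ and $\tilde v_j$ are $\G_{j+1}$-measurable and bounded by $C\Lambda$. Let $d_j=v_j-\tilde v_j$. Then $d_{n+1}=0$ and $d_n\ge e^3/2$. Write $U^\theta=\theta U+(1-\theta)\tilde U$. For $j_0\le j<n$, equation \eqref{cascade} gives
\begin{equation}\label{recursion}
d_j=\Lambda a_jd_{j+1}+b_jd_{j+2},
\end{equation}
where
\begin{align*}
a_j&=\int_{I_j}4^je^{-3\cdot4^js}\chi_j(s)\int_0^1\cos U^\theta_{j+1}(s)\,d\theta\,ds,\\
b_j&=\int_{I_j}4^je^{-15\cdot4^js}\chi_j(s)\int_0^1\frac{d\theta}{1+(U^\theta_{j+2}(s)/\Lambda)^2}\,ds .
\end{align*}
The variable $b_j$ is $\G_{j+2}$-measurable. With $R_j=1+\sup_{I_j}G_{j+2}^2$ we have
\[
|a_j|\le1,\qquad c/R_j\le b_j\le1,\qquad\E R_j\le C .
\]
For $j_0<j\le n$ we measure the difference by the $\G_{j+1}$-measurable variable
\[
N_j=\max\big(\Lambda^{1/2}|d_j|,\ b_{j-1}|d_{j+1}|\big).
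\]
Note that $N_n\ge1$. Let $j_0<j<n$. By \eqref{recursion},
\begin{equation}\label{back}
b_j|d_{j+2}|\le|d_j|+\Lambda|d_{j+1}| .
\end{equation}
Since $|d_{j+1}|\le N_j/b_{j-1}$, we always have
\begin{equation}\label{worst}
N_{j+1}\le C\Lambda R_{j-1}N_j .
\end{equation}
Here $R_{j-1}$ is independent of $\G_{j+2}$. In particular, all the $N_j$ are positive.

We now improve \eqref{worst} on the event $\{N_{j+1}\le1\}\in\G_{j+2}$, where $|d_{j+1}|\le1$. The oscillation of $U^\theta_{j+1}$ on $I_j$ is at most $\eta_j=\operatorname{osc}_{I_j}G_{j+1}+C/\Lambda$. This variable is independent of $\G_{j+2}$, its law does not depend on $j$, and it tends to zero in probability as $\Lambda\to\infty$. Freeze $U^\theta_{j+1}$ at time $3t_j$ in the formula for $a_j$, and integrate in $\theta$. Since $|d_{j+1}|\le1$, this gives
\[
\big|a_j-\bar a\cos\big(G_{j+1}(3t_j)+\varphi\big)\big|\le\eta_j,
\]
with $\G_{j+2}$-measurable $\varphi$ and $\bar a\in[c,1]$. The variable $G_{j+1}(3t_j)$ is independent of $\G_{j+2}$ and has a fixed nondegenerate Gaussian law. So the cosine lies in any given interval of length $\delta$ with conditional probability at most $C\sqrt\delta$. Hence there is an absolute $\delta>0$ such that, for all large $\Lambda$ and every $\G_{j+2}$-measurable $u$,
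\[
\P\big(|a_j-u|\le\delta\,\big|\,\G_{j+2}\big)\le\tfrac1{10}\qquad\text{on }\{N_{j+1}\le1\}.
\]
Choose $u=-b_jd_{j+2}/(\Lambda d_{j+1})$ when $d_{j+1}\ne0$. By \eqref{recursion}, the event $\Gamma=\{|d_j|\ge\delta\Lambda|d_{j+1}|\}$ has conditional probability at least $9/10$. On $\Gamma$, inequality \eqref{back} gives
\begin{equation}\label{typical}
N_{j+1}\le(1+\delta^{-1})|d_j|\le C\Lambda^{-1/2}N_j .
\end{equation}

Put $q=1/\log\Lambda$. On $\{N_{j+1}\le1\}$, by \eqref{typical}, \eqref{worst} and H\"older's inequality,
\[
\E\big[(N_{j+1}/N_j)^q\,\big|\,\G_{j+2}\big]\le(C\Lambda^{-1/2})^q+(C\Lambda)^q\,10^{q-1}.
\]
As $\Lambda\to\infty$ the right side tends to $e^{-1/2}+e/10<9/10$. On $\{N_{j+1}>1\}$, estimate \eqref{worst} gives $\E[N_j^{-q}\,|\,\G_{j+2}]\le(C\Lambda)^q$, which tends to $e$. We can therefore fix $\Lambda$ so large that $\E N_j^{-q}\le\frac9{10}\E N_{j+1}^{-q}+3$. Since $N_n\ge1$, downward induction yields
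\begin{equation}\label{moment}
\E\big[N_j^{-q}\,\big|\,PW\big]\le30,\qquad j_0<j\le n .
\end{equation}

\step{III step. Conclusion.} Choose a deterministic $j$ with $\P(j_0<j)\ge1/2$. On this event $N_j\le C(j,\Lambda)\,|X^n_1-\tilde X^n_1|$ for all $n>j$. By \eqref{moment} and Markov's inequality, there is $r>0$ such that
\[
\P\big(|X^n_1-\tilde X^n_1|\ge r\big)\ge\tfrac14\qquad\text{for all }n>j .
\]
By compactness of $Q$, the sequences $(X^n)$ and $(\tilde X^n)$ are tight in $C([0,\infty);H)$. Each coordinate of $F^n$ and of $\tilde F^n$ eventually equals the corresponding coordinate of $F$, which is bounded and continuous. So any limit in law $(X,\tilde X,W)$ of $(X^n,\tilde X^n,W)$ consists of two solutions of \eqref{sde} starting at $x^*$, with the same noise. By the portmanteau theorem, $\P(|X_1-\tilde X_1|\ge r)\ge1/4$. Thus pathwise uniqueness fails. The same compactness argument gives a weak solution for every $x\in H$.

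Finally, \eqref{coord} expresses $W$ as a measurable function of $X$. By the first step, the joint law of $(X,W)$ is therefore unique. If one solution starting at $x^*$ were a measurable function of its noise, every solution would be the same function of its noise. This would force $X=\tilde X$. Hence no strong solution exists. \qed

\end{document}
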